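# Sections of definite lattices and the local–global principle in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive definite integral lattice of rank $n\ge3$. We show that $L$ represents almost all lattices of rank $n-1$ that it represents locally, and we determine the size of the exceptional set. The number of isometry classes of hyperplane sections of $L$ of determinant at most $X$ is asymptotic to $CX^{n/2}(\log X)^{-1/2}$, where $C$ depends only on the genus. For an individual determinant with $k$ prime factors, the proportion of exceptions within the spinor genus is $O(e^{-ck\log k})$, which is best possible apart from $c$.

## §0. Introduction

Let $L$ be a positive definite integral lattice of rank $n\ge 3$. By a *section* of $L$ we mean a primitive sublattice of rank $n-1$. Write $N_L(X)$ for the number of isometry classes of sections of $L$ of determinant at most $X$. Write $N(X)$ for the number of classes of determinant at most $X$ that are sections of some lattice in the genus of $L$. These are the positive definite classes of rank $n-1$ that $L$ represents primitively over every $\mathbb Z_p$. Thus
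$$E(X)=N(X)-N_L(X)$$
counts the failures of the local–global principle in codimension one.

What is known about that principle for primitive representations depends on the codimension.

(i) In codimension at least three it holds for all lattices of large minimum. This is due to Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW], following [HKK] and [EV].

(ii) In codimension two the same is conjectured, with the spinor genus in place of the genus. Duke and Schulze-Pillot [DS] proved this for $n=3$. Kim, Wieser and Yang [KWY] proved it for $n=4$ and primitive binary forms satisfying two splitting conditions.

(iii) In codimension one, which includes Gauss's problem of representing binary forms by ternary forms, the stabiliser of a section is finite and there is no orbit to equidistribute. Kitaoka [Ki, §6.4] showed that $L$ has a section that no other class in its genus represents. In the other direction, Hsia, Jöchner and Shao [HJS] proved a conjecture of Friedland by showing that any two lattices in a genus have a section in common.

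For $n=2$, Bernays [Be] proved that $N_L(X)\sim N(X)\sim CX/\sqrt{\log X}$, and Bourgain and Fuchs [BF] bounded the exceptional set with uniformity in the discriminant. Both arguments use the group structure on the set of classes. For $n\ge3$ there is no such structure. The results on representations of integers give $N_L(X)\gg N(X)$, but we know of no earlier result deciding whether $N_L(X)\sim N(X)$.

The following heuristic suggests the answer. Suppose the genus is a single spinor genus, and let $\mu_L$ be the share of the class of $L$ in its mass. A section whose determinant has $k$ prime factors lies in about $2^k$ lattices of the genus, and a reflection matches these in isometric pairs. If they were otherwise independent, all would miss the class of $L$ with probability
$$(1-\mu_L)^{2^{k-1}}.\tag{0.1}$$
So exceptions should have positive density for prime determinants and be very rare for typical ones. Theorem 2 below proves (0.1) in a suitable range, together with the following uniform bound.

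**Theorem 2′.** *There is $c=c(L)>0$ with the following property. Let $D$ have $k\ge1$ distinct prime factors. Among the classes of determinant $D$ that are sections of the genus of $L$, the proportion that are sections of the spinor genus of $L$ but not of $L$ is $O(e^{-ck\log k})$.*

Our main result concerns all determinants up to $X$. Here $\log_j$ is the $j$-fold iterated logarithm.

**Theorem 3.** *There is $C>0$, depending only on the genus of $L$, such that*
$$N_L(X)\sim N(X)\sim C\,\frac{X^{n/2}}{\sqrt{\log X}}.\tag{0.2}$$
*If the genus contains more than one spinor genus, then*
$$E(X)\asymp \frac{X^{n/2}}{(\log X)^{3/4}}.\tag{0.3}$$
*If it is a single spinor genus with more than one class, then*
$$E(X)=\frac{X^{n/2}}{\log X}\exp\Big(\Big(\frac1{\log 2}+o(1)\Big)\log_3X\,\log_4X\Big).\tag{0.4}$$
*The estimates (0.3) and (0.4) also hold when representations are not required to be primitive.*

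In the remaining case, class number one, $E(X)=0$. Sections of bounded minimum number only $O(X^{(n-1)/2})$, so a hypothesis of large minimum changes none of these estimates.

Applying (0.2) to each class strengthens the theorem of [HJS] from one section to almost all of them.

**Corollary 4.** *Almost every class of sections of $L$ occurs as a section of every lattice in the genus of $L$.*

For example, almost every class of sections of $E_8^3$ occurs in the Leech lattice.

The lattices with a given section form cubes whose edges are neighbour steps in the sense of Kneser. Chenevier [Ch] studied the statistics of a single step. Theorem 1 shows that each new direction in a random cube essentially squares the probability that all vertices miss the class of $L$. For subset sums in a finite abelian group such squaring is an averaging identity, and [BF] combines it with an upper bound sieve; see also [ER]. Here the event in question is defined at a level that grows with the cube, so the identity is replaced by a spectral gap uniform in the level. In §2 we use theta series to compare cubes coming from sections with random cubes. In §3 we sum over the determinant.

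Implied constants may depend on $L$, and for $n=3$ they are ineffective. A divisor $b$ of $m$ is *unitary* if $(b,m/b)=1$.

## §1. A result on cubes of neighbours

**(1).** Let $V=L\otimes\mathbb Q$, with bilinear form $B$ and $Q(x)=B(x,x)$. We have $B(L,L)\subset\mathbb Z$, and we put $\Delta=\det L$. A prime is *good* if it does not divide $2\Delta$, and *bad* otherwise. The reflection in a vector $v$ is $s_v$.

Let $G=O(V)$. Let $K$ be the stabiliser of $L$ in $G(\mathbb A_f)$, and let $G'$ be the image of $\mathrm{Spin}(\mathbb A_f)$. The space $Y=G(\mathbb Q)\backslash G(\mathbb A_f)$ is compact. Denote its invariant probability measure by $\nu$, and right translation by $\rho$. Under $g\mapsto gL$, the class of a lattice $M$ in the genus receives measure proportional to $1/|O(M)|$.

The spinor genera form the finite elementary abelian $2$-group
$$\Gamma=G(\mathbb A_f)/G(\mathbb Q)G'K.$$
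Let $Y_0=\{g: gL\in\operatorname{spn}L\}$, with normalised measure $\nu_0$, and let $\mu_L=\nu_0\{g:gL\cong L\}>0$.

For each good $p$, fix $x,x'\in L_p$ with $Q(x)=Q(x')=0$ and $B(x,x')=1$. Let $h\in G(\mathbb Q_p)$ send $x,x'$ to $p^{-1}x,px'$ and fix their orthogonal complement. Let $\sigma_{p^e}\in G(\mathbb Q_p)$ be the reflection in $x+p^ex'$. Then $\sigma_{p^e}\in h^eK_p$.

For $(d,2\Delta)=1$ put $\sigma_d=\prod_{p^e\|d}\sigma_{p^e}$, and let $[d]$ be its image in $\Gamma$. As $h$ has spinor norm $p$, the usual description of $\Gamma$ by spinor norms ([OM, §102], [Ch, §3]) gives:

(1.1) *If $\psi$ is a nontrivial character of $\Gamma$, then $d\mapsto\psi([d])$ is a nonprincipal real Dirichlet character modulo $8\Delta$.*

**Lemma 1.** *Let $p$ be good and $e\ge1$. If $v\in\mathbb Z_px+p^eL_p$ is primitive in $L_p$ and $\operatorname{ord}_pQ(v)=e$, then $s_vL_p=\sigma_{p^e}L_p$.*

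**Proof.** After scaling by a unit, $v=x+p^ez$ with $z\in L_p$. Since $Q(v)=p^e(2B(x,z)+p^eQ(z))$, the number $B(x,z)$ is a unit. Put
$$L_0=\{w\in L_p:B(w,x)\in p^e\mathbb Z_p\}.$$
Then $v\in L_0$ and $B(L_0,v)\subset p^e\mathbb Z_p$, so $s_vL_0=L_0$. Also $L_p=L_0+\mathbb Z_pz$, and
$$s_vz=(1-u)z-up^{-e}x,\qquad u=2p^eB(z,v)/Q(v)\equiv1\pmod{p^e}.$$
Hence $s_vL_p=L_0+\mathbb Z_pp^{-e}x$, which does not depend on $v$. ∎

Let $U_d\subset K$ be the subgroup preserving $\mathbb Z_px+dL_p$ for every $p\mid d$. By Lemma 1, $U_d$ fixes $\sigma_bL$ for each unitary divisor $b$ of $d$.

At $p\mid d$, the group $U_d$ contains the maps $(x,x')\mapsto(ux,u^{-1}x')$ for $u\in\mathbb Z_p^\times$. It also contains a reflection in a vector of unit norm orthogonal to $x,x'$. So it has the same image as $K_p$ under determinant and spinor norm, and therefore
$$G'U_d=G'K\ \text{ acts transitively on }Y_0.\tag{1.2}$$

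**(2).** Let $L^2_0\subset L^2(Y)$ be the orthogonal complement of the $G'$-invariant functions. It is stable under $G(\mathbb A_f)$. Put $\xi(b)=\tau(b)b^{-1/2}$, where $\tau$ is the divisor function.

The next lemma is an instance of the restriction principle of Burger–Sarnak [BS] and Clozel–Ullmo [CU]. We give the proof, because we need a bound that does not depend on the level of $F$.

**Lemma 2.** *Let $(b,2\Delta)=1$, and let $F\in L_0^2$ be $K_p$-invariant for all $p\mid b$. Then*
$$|\langle\rho(\sigma_b)F,F\rangle|\le\xi(b)\|F\|^2.\tag{2.1}$$

**Proof.** Let $\pi_p$ denote averaging over $K_p$. The operators $\pi_p\rho(\sigma_{p^e})\pi_p$ are self-adjoint, preserve $L^2_0$, and commute for different $p$. It therefore suffices to show that $|\langle\rho(h^e)F,F\rangle|\le\xi(p^e)\|F\|^2$ for one prime $p$, with $F$ locally constant and $K_p$-invariant.

Choose a rational ternary subspace $W\subset V$ with $L_p\cap W_p$ unimodular. All hyperbolic pairs in $L_p$ are $K_p$-conjugate, so we may assume $x,x'\in W_p$. The group $H=SO(W)$ is the projective unit group of a definite quaternion algebra split at $p$. Under $H(\mathbb Q_p)\cong PGL_2(\mathbb Q_p)$, the element $h$ becomes $\operatorname{diag}(1,p)$.

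Let $f\in L^2(H(\mathbb Q)\backslash H(\mathbb A_f))$ be fixed by $H(\mathbb Z_p)$. Write $f=f_0+f_1$, where $f_1$ is the projection to the one-dimensional representations. These are quadratic characters, so $\rho(h^2)f_1=f_1$. The Jacquet–Langlands correspondence and the Ramanujan bound in weight two give $|\langle\rho(h^l)f_0,f_0\rangle|\le\xi(p^l)\|f\|^2$. Hence, for every $l\ge1$,
$$|\langle\rho(h^e)f,f\rangle|\le\xi(p^e)\|f\|^2+\|f_1\|^2\le(\xi(p^e)+\xi(p^{2l}))\|f\|^2+\operatorname{Re}\langle\rho(h^{2l})f,f\rangle.$$

Apply this to $f(t)=F(tg)$, where $g\in G(\mathbb A_f^p)$ has trivial component at $p$. Let $\nu_g$ be the image in $Y$ of the Haar probability measure under $t\mapsto tg$, and put $\Phi_l=(\rho(h^l)F)\overline F$. We obtain
$$|\nu_g(\Phi_e)|\le(\xi(p^e)+\xi(p^{2l}))\nu_g(\Phi_0)+\operatorname{Re}\nu_g(\Phi_{2l}).\tag{2.2}$$

We claim that (2.2) also holds with $\nu$ in place of $\nu_g$. Let $U=U_pU^p$ be a compact open subgroup fixing the three functions. On the finite set $Y/U$ consider the random walk $yU\mapsto yugU$. Here $u$ is uniform in $U^p$, and $g$ is uniform in a finite subset of $G(\mathbb A_f^p)$ containing $1$. The walk preserves $\nu$ and is aperiodic. Since $G(\mathbb Q)$ is dense in $G(\mathbb Q_p)$, it is irreducible if the finite subset is large enough. Started from $\nu_1$, its distributions are mixtures of the $\nu_g$ and converge to $\nu$. As (2.2) is preserved by mixtures and limits, the claim follows.

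Now average over $1\le l\le l_0$ and let $l_0\to\infty$. The mean ergodic theorem gives
$$|\langle\rho(h^e)F,F\rangle|\le\xi(p^e)\|F\|^2+\|F_1\|^2,$$
where $F_1$ is the projection of $F$ to the $h^2$-fixed vectors. By Mautner's lemma, $F_1$ is fixed by the Eichler transformations attached to $x$ and to $x'$. These generate the image of $\mathrm{Spin}(V_p)$. By strong approximation $F_1$ is $G'$-invariant, so $\|F_1\|^2=\langle F,F_1\rangle=0$. ∎

**(3).** Let $b_1,\dots,b_j$ be pairwise coprime and prime to $2\Delta$, with $[b_i]=1$ for all $i$. For $0\le i\le j$ define
$$E_i=\{g\in Y_0:\ g\sigma_bL\not\cong L\text{ for every subproduct }b\text{ of }b_1,\dots,b_i\},\qquad\beta_i=\nu_0(E_i).\tag{3.1}$$
The empty product $b=1$ is included. The involution $\sigma_{b_i}$ preserves $Y_0$, and $E_i=E_{i-1}\cap E_{i-1}\sigma_{b_i}$.

Put $F=1_{E_{i-1}}-\beta_{i-1}1_{Y_0}$ and $d=b_1\cdots b_{i-1}$. Then $F$ is $U_d$-invariant, so it is $K_p$-invariant for $p\mid b_i$. Its projection to the $G'$-invariant functions is supported on $Y_0$, is constant there by (1.2), and has mean zero. Thus $F\in L^2_0$. Moreover
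$$\langle\rho(\sigma_{b_i})F,F\rangle=\nu(Y_0)(\beta_i-\beta_{i-1}^2),\qquad\|F\|^2\le\nu(Y_0)\beta_{i-1}.$$
Lemma 2, followed by induction on $j$, now gives the result of this section.

**Theorem 1.** *In the notation (3.1), $\beta_0=1-\mu_L$ and*
$$|\beta_i-\beta_{i-1}^2|\le\xi(b_i)\beta_{i-1}\qquad(1\le i\le j).\tag{3.2}$$
*In particular,*
$$|\beta_j-(1-\mu_L)^{2^j}|\le2^j\max_i\xi(b_i).\tag{3.3}$$

## §2. Application to sections of a given determinant

**(4).** Let $M^\#$ denote the dual of $M$. Let $D_0$ be the greatest common divisor of the integers $\Delta Q(v)$, $v\in L^\#$. It has only bad prime factors. Put $Q^*=\Delta Q/D_0$.

A *pair of norm $m$* is $(M,v)$, where $M\subset V$ lies in the genus of $L$, and $v\in M^\#$ is primitive with $Q^*(v)=m$. Its section $S=M\cap v^\perp$ has determinant
$$D=\Delta Q(v)=D_0m.\tag{4.1}$$
We use the following sets of classes.

- $\mathcal Q(m)$ consists of the sections of pairs of norm $m$.
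- $\mathcal E(m)\subset\mathcal Q(m)$ consists of those that are not sections of $L$.
- $\mathcal E_0(m)\subset\mathcal E(m)$ consists of those that are sections of some lattice in $\operatorname{spn}L$.

Given a pair, let $\mathcal L(S)$ be the set of lattices $M'\subset V$ in the genus with $M'\cap v^\perp=S$. It is the product of the corresponding local sets $\mathcal L_p$. By (4.1) and its local form, $v$ is primitive in the dual of every member of these sets. By Witt's theorem, $S$ is a section of $L$ if and only if some member of $\mathcal L(S)$ is isometric to $L$.

**Lemma 3.** *If $p\nmid m$, then $\mathcal L_p=\{M_p\}$. If $p\mid m$ is good, then $\mathcal L_p$ consists of the two distinct lattices $M_p$ and $s_vM_p$. If $p$ is bad, then $|\mathcal L_p|\ll1$.*

**Proof.** Let $M'\in\mathcal L_p$. Orthogonal projection maps $M'^\#$ onto $S_p^\#$, with kernel $\mathbb Z_pv$.

Suppose $p\nmid m$. Then $Q(v)$ divides all values of $Q$ and of $2B$ on $M'^\#$. Hence
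$$M'^\#\subset\{w+tv:\ w\in S_p^\#,\ 2t\in\mathbb Z_p,\ Q(w)+t^2Q(v)\in Q(v)\mathbb Z_p\}.$$
For a given $w$ these conditions determine $t$ modulo $\mathbb Z_p$, also when $p=2$. So the inclusion is an equality, and $M'$ is unique.

In general $M'=S_p+\mathbb Z_p(w'+v/Q(v))$, and $M'$ is determined by the class of $w'$ in $\mathcal D=S_p^\#/S_p$. Integrality gives $Q(w')\equiv-\Delta/D\pmod{\mathbb Z_p}$. Let $w$ be the class belonging to $M_p$. From $\Delta M_p^\#\subset M_p$ we get $\Delta\mathcal D\subset\mathbb Z_pw$. Thus $\Delta w'=\lambda w$ for some $\lambda$ modulo $D$, and
$$(\lambda^2-\Delta^2)\Delta\in D\mathbb Z_p.$$
This leaves $O(1)$ values of $\lambda$, and each gives at most $\Delta^{n-1}$ values of $w'$.

For good $p$ it gives $w'=\pm w$, corresponding to $M_p$ and $s_vM_p$. In that case $w$ generates $\mathcal D$, which has odd order, so $w\ne-w$ when $p\mid m$. ∎

For a unitary divisor $b$ of $m$ prime to $2\Delta$, let $M_b\in\mathcal L(S)$ be obtained from $M$ by applying $s_v$ at the primes dividing $b$.

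The isometry classes of pairs with section $S$ are the orbits of $O(S)$ on $\mathcal L(S)$. So for every isometry-invariant function $\Phi$ of pairs of norm $m$,
$$\sum_M\frac1{|O(M)|}\sum_v\Phi(M,v)=\sum_{S\in\mathcal Q(m)}\frac1{|O(S)|}\sum_{M\in\mathcal L(S)}\Phi(M,v),\tag{4.2}$$
where $M$ on the left runs over the classes in the genus.

Let $R(m)$ be the value of (4.2) for $\Phi=1$, divided by the mass of the genus. When $R(m)\ne0$, let $\Pr_m$ be the probability measure on pairs proportional to (4.2). Since $|O(S)|\ll1$ and $|\mathcal L(S)|\asymp2^{\omega(m)}$, every $\mathcal A\subset\mathcal Q(m)$ satisfies
$$|\mathcal A|\asymp2^{-\omega(m)}R(m)\Pr\nolimits_m(S\in\mathcal A).\tag{4.3}$$

The number $R(m)$ is a genus average of primitive representation numbers, so Siegel's formula applies to it. At a bad prime the primitive local density is either $0$ or $\asymp1$, by Hensel's lemma. Thus, when $R(m)\neq0$,
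$$R(m)\asymp m^{n/2-1}\mathfrak S(m),\qquad\mathfrak S(m)=\prod_{p\text{ good}}\alpha_p(m),\tag{4.4}$$
where $\alpha_p(m)=p^{1-n}\#\{u\in L_p/pL_p:u\ne0,\ Q^*(u)\equiv m\}$. For $n\ge4$,
$$\alpha_p(m)=1+O((p,m)p^{-2}),\qquad\alpha_p(m)\ge1-1/p.\tag{4.5}$$
For $n=3$ there is a constant $c_0>0$ with
$$\mathfrak S(m)=c_0\sum_{q\ge1}\frac{\chi_m(q)}q,\qquad\chi_m=\Big(\frac{-4\Delta^2D_0m}{\cdot}\Big).\tag{4.6}$$
Using Siegel's lower bound when $n=3$, we see that $R(m)\ne0$ implies $R(m)\gg_\varepsilon m^{n/2-1-\varepsilon}$.

**(5).** We need the following form of the theorems of Kloosterman and Duke–Schulze-Pillot. It is derived from published estimates in the Appendix. Write $r(\Lambda,m)$ for the number of vectors of norm $m$ in $\Lambda$.

**Lemma 4.** *Let $\Lambda,\Lambda'$ be positive definite integer-valued quadratic lattices of rank $n\ge3$ and level $N$, in the same spinor genus. Then for all $m\ge1$,*
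$$|r(\Lambda,m)-r(\Lambda',m)|\ll_n N^{O_n(1)}m^{n/2-1-1/30}.$$

Let $b_1,\dots,b_j$ be as in (3). Suppose they are unitary divisors of $m$, and put $d=b_1\cdots b_j$. Let $\mathcal B$ be the event that $M\in\operatorname{spn}L$ and $M_b\not\cong L$ for every subproduct $b$. We show that, for constants $A\ge1$ and $0<\delta<1/30$,
$$\Pr\nolimits_m(\mathcal B)=\beta_j\Pr\nolimits_m(M\in\operatorname{spn}L)+O(d^Am^{-\delta}).\tag{5.1}$$

Let $\Lambda_d$ be the lattice of $u\in L^\#$ with $u\in\mathbb Z_px+dL_p$ for all $p\mid d$. Let $r_d(g)$ count the $v\in g\Lambda_d$ that are primitive in $gL^\#$ and have $Q^*(v)=m$. For such $v$ and $M=gL$, Lemma 1 gives
$$M_b=g\sigma_bL.\tag{5.2}$$

Every primitive vector of norm $m$ spans an isotropic line modulo $d$. The group $K$ permutes these lines transitively, with stabiliser $U_d$. So every pair arises as in (5.2), and the spinor genus of $M_b$ is that of $M$ multiplied by $[b]$. It also follows that
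$$R(m)\Pr\nolimits_m(\mathcal B)=[K:U_d]\int_{E_j}r_d\,d\nu,\qquad R(m)\Pr\nolimits_m(M\in\operatorname{spn}L)=[K:U_d]\int_{Y_0}r_d\,d\nu.\tag{5.3}$$

It remains to see that $r_d$ is nearly constant on $Y_0$. By (1.2) we may take $g\in G'$. With norms measured by $Q^*$, Möbius inversion gives
$$r_d(g)=\sum_{c^2\mid m}\mu(c)\,r\big(g(\Lambda_d\cap cL^\#),m\big).$$
Write the squarefree number $c$ as $c_1c_2$, with $c_1\mid d$ and $(c_2,d)=1$. The representation number here equals $r(g(\Lambda_d\cap c_1L^\#),m/c_2^2)$. The lattice $\Lambda_d\cap c_1L^\#$ contains $dL^\#$, so its level is $\ll d^{2n}$. By Lemma 4,
$$r_d(g)=r_d(1)+O(d^{O(1)}m^{n/2-1-1/30+\varepsilon}).$$
Insert this in (5.3), and use $[K:U_d]\le d^n$ and the lower bound for $R(m)$. This proves (5.1).

Now let $S\in\mathcal E_0(m)$, and choose $M\in\mathcal L(S)\cap\operatorname{spn}L$. The lattices $M_b$ with $[b]=1$ make up a proportion $\gg1$ of $\mathcal L(S)$, and each of them gives a pair in $\mathcal B$. Hence (4.2) and (5.1) imply
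$$|\mathcal E_0(m)|\ll|\mathcal Q(m)|\,(\beta_j+d^Am^{-\delta}).\tag{5.4}$$

**(6).** We make two choices of the $b_i$.

First let $k=\omega(m)$ be large, and put $\kappa=\delta/(4A)$. List the powers of good primes exactly dividing $m$ as $P_1<P_2<\cdots$. Keep those with index between $\kappa k/2$ and $\kappa k$. Their product is at most $m^{2\kappa}$, and each is at least $\kappa k/2$. Pair off those with the same image in $\Gamma$. This gives $j\ge\kappa k/5$ products $b_i$, with $[b_i]=1$ and $\xi(b_i)\le k^{-1/2}$. By (3.2),
$$\beta_i\le\beta_{i-1}(\beta_{i-1}+k^{-1/2}).$$
Since $\beta_0<1$ is fixed, $\beta_i\le k^{-1/2}$ after $O(\log k)$ steps. Each later step multiplies $\beta_i$ by at most $2k^{-1/2}$. Thus $\beta_j\ll e^{-ck\log k}$ for some $c>0$. The other term in (5.4) is at most $m^{-\delta/2}\le(k!)^{-\delta/2}$.

Next suppose that $\Gamma$ is trivial and that $m=P_1\cdots P_k$ is prime to $2\Delta$. By Lemma 3, $\mathcal L(S)$ consists of exactly the $2^k$ lattices $M_b$, and $s_vM_b=M_{m/b}$. Take $b_i=P_i$ for $i<k$. Then $\mathcal B$ is precisely the event $S\in\mathcal E(m)$, and (5.1) and (3.3) give its probability.

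The two cases yield the following statement, which contains Theorem 2′.

**Theorem 2.** *There are $c,A,\delta>0$ such that the following hold whenever $\mathcal Q(m)\neq\emptyset$ and $k=\omega(m)\ge1$.*

*(a) We have $|\mathcal E_0(m)|\ll e^{-ck\log k}|\mathcal Q(m)|$.*

*(b) Suppose the genus is a single spinor genus and $(m,2\Delta)=1$. Write $m=P_1\cdots P_k$, where $P_1<\dots<P_k$ are powers of distinct primes. If classes are weighted by $1/|O(S)|$, then the proportion of $\mathcal E(m)$ in $\mathcal Q(m)$ is*
$$(1-\mu_L)^{2^{k-1}}+O\big(2^kP_1^{-1/3}+(m/P_k)^Am^{-\delta}\big).\tag{6.1}$$

Part (a) is best possible in general, apart from $c$. Take $L=E_8\perp\mathbb Z$, whose spinor genus contains $\mathbb Z^9$. Let $m$ be the product of the first $k$ primes, and let $v\in\mathbb Z^7\subset\mathbb Z^9$ be primitive of norm $m$. The resulting section contains $\mathbb Z^2$, which $L$ does not represent. So $|\mathcal E_0(m)|\ge1$, while $|\mathcal Q(m)|\ll m^{9/2}=e^{O(k\log k)}$.

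## §3. Counting sections

**(7).** We now prove Theorem 3. By (4.1) we may count by $m\le X$. Let $\theta(b)$ be the proportion of $u\in L^\#/bL^\#$ with $b\mid Q^*(u)$. It is multiplicative, and $\theta(p)\le2/p$ for good $p$.

**Lemma 5.** *Let $b\le X^{1/(20n)}$, and let $\mathcal P$ be any set of good primes up to $X$ that do not divide $b$. Then*
$$\sum_{\substack{m\le X,\ b\mid m\\ \operatorname{ord}_pm\ne1\ (p\in\mathcal P)}}R(m)\ll\theta(b)X^{n/2}\prod_{p\in\mathcal P}\Big(1-\frac1p\Big).$$

**Proof.** For each class $M$ we sift all $v\in M^\#$ with $Q^*(v)\le X$ and $b\mid Q^*(v)$. The condition $p\,\|\,Q^*(v)$ depends on $v$ modulo $p^2$, and it has density $1/p+O(p^{-2})$ because $n\ge3$. Imposing it at every prime dividing a squarefree $q\le X^{1/20}$ gives a lattice point count with error $O(bq^2X^{(n-1)/2})$. Since $\theta(b)\ge b^{-n}$, these errors are negligible in Selberg's sieve of level $X^{1/20}$. Including the primes beyond the sifting range changes the product by a bounded factor. ∎

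For $n=3$ we shall truncate (4.6). Jutila's estimate [Ju] gives, uniformly in $y$,
$$\sum_{m\le X}\Big|\sum_{q\le y}\chi_m(q)\Big|^2\ll Xy(\log X)^{O(1)}.$$
Let $T$ be a sufficiently large fixed power of $\log X$. Partial summation and Cauchy–Schwarz then give
$$\sum_{m\le X}\Big|\sum_{q>T}\frac{\chi_m(q)}q\Big|\ll\frac X{(\log X)^2}.\tag{7.1}$$

The form $Q^*$ takes a unit value on $L_p^\#$ for each bad $p$. So there is a reduced class $a$ modulo $8\Delta$ such that $R(m)\ne0$ for all $m\equiv a$.

**Lemma 6.** *Let $0\le w(b)\le1$ be supported on squarefree $b\le X^{1/4}$ prime to $2\Delta$. For some constant $c_1>0$, and with $P$ running over primes,*
$$\sum_bw(b)\sum_{\substack{X/2<bP\le X\\ bP\equiv a\ (8\Delta)}}R(bP)\ge\frac{c_1X^{n/2}}{\log X}\sum_b\frac{w(b)\varphi(b)}{b^2}-O\Big(\frac{X^{n/2}}{(\log X)^2}\Big).$$

**Proof.** For $n\ge4$, (4.5) gives $\mathfrak S(bP)\gg\varphi(b)/b$, and the prime number theorem in progressions finishes the proof.

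For $n=3$ we sum (4.6). The integers $bP$ are distinct, so (7.1) disposes of $q>T$. For nonsquare $q\le T$, the Siegel–Walfisz theorem bounds the sum of $\chi_{bP}(q)$ over $P$ by $O(Xb^{-1}(\log X)^{-4})$. The terms with $q$ a square are nonnegative, and $q=1$ supplies the main term. ∎

**(8). Upper bounds.** Suppose $\mathcal E(m)\ne\mathcal E_0(m)$. Then the elements $[p]$, for good $p\,\|\,m$, do not generate $\Gamma$, since otherwise every $\mathcal L(S)$ would meet $\operatorname{spn}L$. So one of the characters $\chi$ in (1.1) equals $1$ at all these primes.

Let $\mathcal P$ contain every good $p\le X$ with $\chi(p)=-1$, and contain each other good $p\le X$ independently with probability $1/2$. Such an $m$ survives the sieve in Lemma 5 with probability at least $2^{-\omega(m)}$. Taking expectations and using (4.3), we get
$$\sum_{m\le X}|\mathcal E(m)\setminus\mathcal E_0(m)|\ll X^{n/2}\sum_\chi\prod_{\substack{p\le X\\\chi(p)=-1}}\Big(1-\frac1p\Big)\prod_{\substack{p\le X\\\chi(p)=1}}\Big(1-\frac1{2p}\Big)\ll\frac{X^{n/2}}{(\log X)^{3/4}}.\tag{8.1}$$
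If instead every good prime is chosen with probability $1/2$, the same argument gives
$$\sum_{m\le X,\ b\mid m}|\mathcal Q(m)|\ll\theta(b)\frac{X^{n/2}}{\sqrt{\log X}}\tag{8.2}$$
for every $b\le X^{1/(20n)}$ composed of bad primes.

We turn to $\mathcal E_0(m)$. Fix $0<\eta<\min(\delta/(4A),1/(40n))$, and put
$$J=\lceil3\log_3X\rceil,\qquad z=(\log X)^9,\qquad y=X^{\eta/(2J)}.$$
Let $t=t(m)$ be the number of primes $p\in(z,y]$ with $p\,\|\,m$. If $\Gamma$ is trivial, use these primes as the $b_i$ and put $j(t)=t$. In general, pair them according to their image in $\Gamma$ and put $j(t)=\max(0,\lceil(t-|\Gamma|)/2\rceil)$.

Use $\min(j(t),J)$ of the resulting $b_i$, so that $d\le X^\eta$. For $\sqrt X<m\le X$, (5.4) and (3.3) give
$$|\mathcal E_0(m)|\ll R(m)\big(\beta_0^{2^{\min(j(t),J)}}+(\log X)^{-2}\big).\tag{8.3}$$
We have $\beta_0^{2^J}\ll(\log X)^{-2}$ and $\sum_{m\le X}R(m)\ll X^{n/2}$. The integers $m\le\sqrt X$ are negligible. So only $t<2J+|\Gamma|$ needs further attention.

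For such $t$, apply Lemma 5 with $b$ the product of the $t$ primes, and with $\mathcal P$ the other primes in $(z,y]$. Summing over $b$ gives
$$\sum_{m\le X,\ t(m)=t}R(m)\ll X^{n/2}\frac{\log z}{\log y}(2\log_2X)^t.$$
Therefore
$$\sum_{m\le X}|\mathcal E_0(m)|\ll\frac{X^{n/2}(\log_2X)^2}{\log X}\Big(1+\sum_{t\ge0}(2\log_2X)^t\beta_0^{2^{j(t)}}\Big).\tag{8.4}$$

Suppose $\Gamma$ is trivial, and fix $\varepsilon>0$. For large $X$ and $t\ge(1+\varepsilon)\log_4X/\log2$, the $t$-th term is at most $e^{-t}$. The earlier terms sum to at most
$$\exp\Big(\frac{1+2\varepsilon}{\log2}\log_3X\log_4X\Big).$$
This is the upper bound in (0.4). For general $\Gamma$, the same calculation with the threshold doubled bounds (8.4) by $X^{n/2}(\log X)^{-1+o(1)}$. With (8.1), this gives the upper bound in (0.3).

**(9). Lower bounds.** Lemma 6 with $w(b)=2^{-\omega(b)}$, together with (4.3), gives
$$N(X)\gg X^{n/2}(\log X)^{-1/2}.\tag{9.1}$$

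Suppose $\Gamma$ is trivial and $\mu_L<1$. Put $j=\lfloor\log_4X/\log2\rfloor$, and let $w$ be the indicator of products of $j$ distinct primes in $(z,y]$. For the integers $m=bP$ in Lemma 6, Theorem 2(b) gives
$$\Pr\nolimits_m(S\in\mathcal E(m))=(1-\mu_L)^{2^j}+O((\log X)^{-2})\ge(\log_2X)^{-O(1)}.$$
Since $\sum_{z<p\le y}1/p\sim\log_2X$, we obtain
$$E(X)\gg\frac{X^{n/2}}{\log X}(\log_2X)^{-O(1)}\frac{(\frac14\log_2X)^j}{j!}.$$
This completes the proof of (0.4).

Suppose instead that $\Gamma$ has a nontrivial character $\psi$, with associated Dirichlet character $\chi$. Fix a lattice $M^-$ in the genus on which $\psi=-1$. Take $w(b)=2^{-\omega(b)}$ if $\chi(p)=1$ for all $p\mid b$, and $w(b)=0$ otherwise.

For $m=bP$ as in Lemma 6, any pair of norm $m$ has $M_m=s_vM\cong M$. So $[m]=1$, and hence $\chi(P)=1$ as well. By Lemma 3, $\psi$ is then constant on each $\mathcal L(S)$. Every pair with $M\cong M^-$ therefore gives a member of $\mathcal E(m)$.

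For squarefree locally represented $m\to\infty$, each class in a genus of rank at least three has asymptotically the genus average number of representations ([DS] for $n=3$, and [W2] in general). Thus $\Pr_m(M\cong M^-)\gg1$. Since $\sum_bw(b)\varphi(b)b^{-2}\gg(\log X)^{1/4}$, Lemma 6 completes the proof of (0.3).

Now allow imprimitive representations. A lattice represented by the genus but not by $L$ has some finite index $l$ in a member of some $\mathcal E(m)$. A lattice of rank $n-1$ has $O(l^{n-2+\varepsilon})$ sublattices of index $l$. So the number of exceptions is $\ll\sum_ll^{n-2+\varepsilon}E(X/l^2)$, and the upper bounds persist. The lower bounds used only squarefree $m$, and for these (4.1) forces every representation to be primitive.

**(10). The asymptotic formula.** By (9.1) and the upper bounds, $N_L(X)\sim N(X)$. It remains to evaluate $N(X)$.

We first discard classes with $O(S)\ne\{\pm1\}$. Put $r=n-1\ge2$. The Minkowski-reduced Gram matrix of such a class satisfies one of finitely many nontrivial linear equations. If its diagonal entries have dyadic sizes $A_1\le\dots\le A_r$ with $\prod A_i\ll X$, the number of possibilities is
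$$\ll A_1^{-1}\prod_iA_i^{r-i+1}\ll X^{n/2-1/r}.$$
These classes are negligible, so $N(X)$ is asymptotically twice the corresponding mass.

Apply (4.2) with $\Phi=1/|\mathcal L(S)|$. Use Siegel's formula with the $K_p$-invariant weights $1/|\mathcal L_p|$ at the bad primes. This gives
$$\sum_{S\in\mathcal Q(m)}\frac1{|O(S)|}=\alpha(m)\,2^{-\omega(m)}m^{n/2-1}\mathfrak S(m).$$
Here $\alpha$ is bounded, and depends only on the classes of $m$ in $\mathbb Q_p^\times/\mathbb Z_p^{\times2}$ for bad $p$.

Since $\theta(p^l)\to0$ as $l\to\infty$, (8.2) allows us to restrict to bounded valuations at the bad primes. There $\alpha$ is periodic. By partial summation, it suffices to show that
$$\frac{\sqrt{\log X}}X\sum_{m\le X,\ m\equiv a'\ (q_0)}2^{-\omega(m)}\mathfrak S(m)\tag{10.1}$$
converges for each fixed $a'$ and each fixed $q_0$ composed of bad primes.

Expand $\mathfrak S(m)=\sum_{(q,2\Delta)=1}\gamma_q(m)$, with $\gamma_q$ periodic modulo $q$. For each fixed $q$, the contribution to (10.1) converges by the Selberg–Delange theorem.

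If $n\ge4$, then (4.5) gives $\gamma_q(m)\ll(q,m)q^{-2+\varepsilon}$. The contribution of $q$ is therefore $O(q^{-2+2\varepsilon})$ uniformly in $X$, and dominated convergence applies.

If $n=3$, we use (4.6). A square $q$ contributes $O(1/q)$, which is summable. The terms $q>T$ are negligible by (7.1). The nonsquares $q\le T$ are negligible because
$$\sum_{m\le X}2^{-\omega(m)}\chi(m)\ll X(\log X)^{-2}$$
for nonprincipal $\chi$ of modulus $(\log X)^{O(1)}$. This is the Siegel–Walfisz form of the Selberg–Delange theorem.

So (10.1) converges in all cases. The resulting constant $C$ is positive by (9.1), and Theorem 3 is proved. ∎

## Appendix

We prove Lemma 4. Dividing by the content, we may assume the forms are primitive. The difference of the theta series is a cusp form $f=\sum a(m)e(mz)$ of weight $n/2$ and level $N$, with quadratic character. We use the following published results.

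- The Petersson norm satisfies $\|f\|\ll N^{O(1)}$ [W2, Theorem 1].
- A cusp form $F$ of weight $\ell\ge2$ and level $N$ has $m$-th coefficient
$$\ll_\ell\|F\|\,m^{\ell/2-1/4}(mN)^\varepsilon\tag{A.1}$$
([IK, Corollary 14.24]; see also [W2, §1]).
- For $n=3$, the form $f$ is orthogonal to the unary theta series, and its Shimura lifts are cusp forms of weight two on $\Gamma_0(N)$ ([DS], [Ci]).
- For $n=3$ and $t$ squarefree, [W1, Theorem 1] implies
$$a(tw^2)\ll\|f\|N^\varepsilon t^{13/28+\varepsilon}w^2.\tag{A.2}$$

For $n\ge4$ the first two results suffice, since $n/4-1/4\le n/2-1-1/4$.

For $n=3$ we must improve the dependence on $w$ in (A.2), including at primes dividing $N$. The Shimura lift $F_t$ has coefficients
$$A_t(w)=\sum_{c\mid w}\psi_t(c)\,a(tw^2/c^2),\tag{A.3}$$
where $\psi_t$ is a Dirichlet character. By (A.2), $A_t(w)\ll N^{O(1)}t^{13/28+\varepsilon}w^2$.

For $\gamma\in SL_2(\mathbb Z)$, the form $F_t|\gamma$ is a power series in $e(z/N)$ without constant term. By the maximum principle, $y\max_x|(F_t|\gamma)(x+iy)|$ decreases for $y\ge N$. Coset representatives for $\Gamma_0(N)$ can be chosen with entries $N^{O(1)}$. So the invariant function $\operatorname{Im}z\,|F_t(z)|$ attains its maximum at a point with $\operatorname{Im}z\gg N^{-O(1)}$. Summing the Fourier series at that point gives
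$$\|F_t\|\ll N^{O(1)}t^{13/28+\varepsilon}.$$
Now apply (A.1) to $F_t$, and invert (A.3). For $m=tw^2$ we obtain
$$a(m)\ll N^{O(1)}t^{13/28+\varepsilon}w^{3/4+\varepsilon}\ll N^{O(1)}m^{13/28+\varepsilon}.$$
As $13/28<1/2-1/30$, Lemma 4 follows. ∎
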